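\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[PSC $4$-manifolds with semidefinite universal cover]{Classifying PSC $4$-manifolds with semidefinite universal cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a closed $4$-manifold with positive scalar curvature and residually finite fundamental group. We show that if the intersection form on $\pi_2(N)$ is semidefinite, then a finite cover of $N$ is homotopy equivalent to $\partial W\#k\CP$, where $W$ is a $5$-dimensional thickening of an aspherical $2$-complex. All of these models carry positive scalar curvature. Chodosh, Li and Liokumovich treated the case $\pi_2(N)=0$, in which the complex is a graph.

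We also prove a smooth statement: the cover is assembled by $0$- and $1$-surgeries from orbifolds of positive scalar curvature whose underlying spaces are simply connected. This uses the recent solution of Howie's conjecture on equations over groups.
\end{abstract}

\maketitle

\section*{Introduction}

A closed orientable $3$-manifold with positive scalar curvature (PSC) is a connected sum of spherical space forms and copies of $S^2\times S^1$. Up to finite covers, it is therefore the boundary of a thickened graph. In dimension four one expects $2$-complexes to take the place of graphs. By a \emph{thickening} of a finite $2$-complex $K$ we mean an oriented $5$-dimensional handlebody $W$ with spine $K$. Its boundary is obtained from $S^4$ by surgeries of codimension at least three, so it admits PSC \cite{GL,SY,Carr}.

Chodosh, Li and Liokumovich \cite{CLL} showed that a closed PSC $4$-manifold with $\pi_2=0$ is, up to finite covers and homotopy, still the boundary of a thickened graph. Our main result allows $\pi_2$ to be nonzero and reaches the two-dimensional models. Call a closed $4$-manifold $N$ \emph{semidefinite} if the self-intersection number on $H_2(\tilde N;\ZZ)=\pi_2(N)$ does not take both signs. Here $\tilde N$ is the universal cover.

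\begin{theorem}\label{theo:main}
Let $N$ be a closed, connected, semidefinite smooth $4$-manifold that admits PSC and has residually finite fundamental group. Then a finite cover of $N$ is homotopy equivalent to
\[
\partial W\# k\CP,\qquad k\ge0,
\]
where $W$ is a thickening of a finite aspherical $2$-complex. Conversely, every such connected sum is semidefinite and admits PSC.
\end{theorem}

For example, $S^2\times\Sigma=\partial(D^3\times\Sigma)$ is of this form for any closed oriented surface $\Sigma$ of positive genus. The groups that occur for $\pi_2=0$ are virtually free. Theorem \ref{theo:main} identifies the much larger class that occurs here.

\begin{corollary}
A residually finite group is virtually the fundamental group of a closed semidefinite PSC $4$-manifold if and only if it is virtually the fundamental group of a finite aspherical $2$-complex.
\end{corollary}

\begin{remark}
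Semidefiniteness cannot be dropped. The boundary of a thickened $2$-skeleton of $T^3$ admits PSC and has fundamental group $\ZZ^3$.
\end{remark}

\subsection{Smooth decompositions}
All orbifolds below are closed, oriented and four-dimensional, with isolated singularities. A \emph{$0$-surgery} removes cone neighborhoods of two points and joins the two boundaries by a cylinder $(S^3/\Gamma)\times[0,1]$, where $\Gamma$ may be trivial. A \emph{$1$-surgery} replaces a copy of $S^1\times D^3$ in the regular part by $D^2\times S^2$.

Bamler, Li and Mantoulidis \cite{BLM} proved that every closed oriented PSC $4$-manifold arises by such surgeries from a PSC orbifold with $b_1=0$. They asked whether the components can be taken to have finite orbifold fundamental group, in analogy with dimension three. For semidefinite manifolds we can control the fundamental groups of the underlying spaces.

\begin{theorem}\label{theo:smooth}
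Let $N$ be as in Theorem \ref{theo:main}. Then a finite cover of $N$ is diffeomorphic to a manifold obtained by $0$- and $1$-surgeries from a PSC orbifold, each of whose components has simply connected underlying space.
\end{theorem}

This applies in particular when $\pi_2(N)=0$, since $\pi_1(N)$ is then residually finite by \cite{CLL}. It appears to be new already in that case.

If the second $L^2$-Betti number vanishes, then $N$ is semidefinite. For torsion-free groups we then need neither residual finiteness nor a cover.

\begin{theorem}\label{theo:L2}
Let $N$ be a closed connected oriented PSC $4$-manifold with torsion-free fundamental group and $b_2^{(2)}(N)=0$. Then the conclusions of Theorems \ref{theo:main} and \ref{theo:smooth} hold for $N$ itself, with $k=0$.
\end{theorem}

\subsection{Remarks on related work and on what remains open}
Gromov's conjecture that PSC manifolds have bounded codimension two Urysohn width was recently proved in preprints of OpenAI \cite{OAwidth,OAspectral}. In dimension four this gives maps to $2$-complexes with small fibers, but it does not describe the manifold. We use the metric deformation behind that result (Theorem \ref{theo:stretch}) to find $2$-spheres along which PSC survives surgery. The construction is related to the slicing argument of \cite{CL} and to the surgeries in \cite{BLM}.

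The surgeries define a $2$-complex, and semidefiniteness forces it to be aspherical. The surgery circles then form a nonsingular system of equations over the fundamental groups of the pieces. Howie's conjecture \cite{Howie}, proved in the preprint \cite{OAhowie}, says that such a system cannot kill a nontrivial element. This is used only for the simple connectivity in Theorems \ref{theo:smooth} and \ref{theo:L2}. Our identification of the homotopy type is close to work of Hillman \cite{Hillman} and Hambleton--Kreck--Teichner \cite{HKT}, where the group is assumed to be two-dimensional from the start.

These results fall short of a full classification of PSC $4$-manifolds. We do not treat indefinite forms, and we do not upgrade Theorem \ref{theo:main} to a homeomorphism. In Theorem \ref{theo:smooth} the orbifold fundamental groups are normally generated by the isotropy groups, but we do not show that they are finite. The question of \cite{BLM} is therefore not settled here.

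\subsection{Organization of the paper}
Section \ref{sec:necks} shows how to open a $\mu$-bubble into a product neck. In Section \ref{sec:surgery} we use these necks to decompose a finite cover of $N$. Theorem \ref{theo:smooth} is proved in Section \ref{sec:groups}, Theorem \ref{theo:main} in Section \ref{sec:homotopy}, and Theorem \ref{theo:L2} in Section \ref{sec:L2}.

\section{Inserting necks}\label{sec:necks}

For a metric $g$ and a vector field $X$ on a closed manifold, and for $\theta\in[0,\frac13]$, set
\[
\cR_\theta(g,X)=R_g+2\Div X-(1-\theta)|X|^2,\qquad \gamma=\frac4{1-\theta}.
\]
The function $\cR_\theta$ is concave in $X$ and nondecreasing in $\theta$. If $\cR_\theta\ge c$, then integration by parts gives
\begin{equation}\label{eq:spectral}
\int\gamma|\nabla\psi|^2+R_g\psi^2\ge c\int\psi^2\qquad\text{for all }\psi.
\end{equation}
Conversely, if \eqref{eq:spectral} holds and $\psi>0$ is a first eigenfunction on each component, then the gradient field $X=-\frac\gamma2\nabla\log\psi$ has $\cR_\theta\ge c$. Since $\gamma\le6$, a $4$-manifold satisfying \eqref{eq:spectral} with $c>0$ has positive conformal Laplacian and so admits PSC.

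Fix a subcomplex $L$ of the cube $[0,1]^m$.

\begin{definition}
A \emph{$\delta$-structure} on a manifold is a triple $(g,X,\Phi)$, where $\Phi=(\varphi_1,\dots,\varphi_m)$ is a smooth map to $\RR^m$ with image in $L$, such that
\[
\cR_\delta(g,X)\ge1-\delta\qquad\text{and}\qquad|d\varphi_i|\le\delta\quad\text{for all }i.
\]
On $Y\times I$, it is \emph{cylindrical} if $g=g_Y+v^2dt^2$ and all the data are independent of $t$. It is a \emph{product} if in addition $v=1$ and $X$ is tangent to $Y$.
\end{definition}

A product structure is the same thing as a $\delta$-structure on $Y$. Below, $C$ denotes a constant depending only on $m$, and $\delta$ is assumed small in terms of $m$. A \emph{deformation} is a smooth path of $C\delta$-structures. The number of steps in each construction will be bounded in terms of $m$, so we may enlarge $\delta$ to $C\delta$ after each step.

\begin{lemma}\label{lemm:slow}
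Suppose that a $\delta$-structure is cylindrical on a collar $Y\times I$, with $Y$ closed, and that this cylindrical structure is joined to a second one by a path of cylindrical $\delta$-structures. Then a deformation supported in the collar produces an arbitrarily long piece of the second structure.
\end{lemma}

\begin{proof}
Replace $dt$ by $\rho(t)dt$, keeping the tangential and unit normal components of $X$ fixed. This does not change the structure locally, so we may take $I=[-T,T]$ with $T$ as large as we like.

Parametrize the path by $[0,1]$. Let $\beta:(-1,1)\to[0,1]$ have compact support and equal $1$ near $0$. For $\kappa\in[0,1]$, use at height $t$ the data with parameter $\kappa\beta(t/T)$. The resulting $\cR_\delta$ and $|d\varphi_i|$ differ from their cylindrical values by $O(1/T)$, uniformly in $\kappa$. For large $T$ this is a path of $2\delta$-structures.
\end{proof}

The computation in the next proof is a variant of the comparison for stretched foliations in \cite[\S3]{OAspectral}.

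\begin{proposition}\label{prop:neck}
Consider a $\delta$-structure on a closed oriented manifold of dimension $2$, $3$ or $4$, and fix $j$. There is a compact domain $\Omega$, with smooth and possibly empty boundary $Y$, such that
\[
\{\varphi_j=1\}\subset\operatorname{int}\Omega,\qquad\Omega\subset\{\varphi_j>0\}.
\]
Moreover, a deformation supported in $\{0<\varphi_j<1\}$ makes the structure a product near $Y$. It changes $\Phi$ only by precomposition with self-maps of a thin collar of $Y$.
\end{proposition}

\begin{proof}
\emph{The bubble.} Let $X_1$ be a gradient field with $\cR_\delta(g,X_1)\ge1-\delta$. Put $\chi=\sin^2\alpha(\varphi_j)$, where $\alpha$ is a fixed smooth function with compact support in $(0,1)$ that equals $\pi/2$ on $[\frac15,\frac45]$. Then
\begin{align*}
\cR_\delta\big(g,\chi X_1+(1-\chi)X\big)
&\ge1-\delta+(1-\delta)\chi(1-\chi)|X_1-X|^2\\
&\qquad+2\langle\nabla\chi,X_1-X\rangle\\
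&\ge1-\delta-C\delta^2 .
\end{align*}
By concavity, we may thus assume after a deformation that $X=\nabla f$ on $\{\frac15\le\varphi_j\le\frac45\}$.

Choose regular values $a\in(\frac15,\frac14)$ and $b\in(\frac34,\frac45)$ of $\varphi_j$. On the band $\{a<\varphi_j<b\}$ set
\[
h=\tan\Big(\frac{\pi}{b-a}\Big(\varphi_j-\frac{a+b}2\Big)\Big),\qquad\text{so that }|\nabla h|\le2\pi\delta(1+h^2).
\]
Let $\Omega\supset\{\varphi_j\ge b\}$ minimize
\[
\int_{\partial\Omega}e^{-f}-\int(1_\Omega-1_{\Omega_0})he^{-f}
\]
among sets that differ from a reference set $\Omega_0=\{\varphi_j\ge c\}$, $a<c<b$, in a compact subset of the band. A minimizer with smooth boundary $Y$ exists; see \cite{Gromov}, \cite[\S2]{Zhu} and \cite[\S3]{CL}. (A component of the band that does not join the two levels is simply assigned to one side.)

For a hypersurface with unit normal $e$, second fundamental form $A$ and mean curvature $H$, write $S=H-\langle X,e\rangle$. On $Y$ we have $S=h$ for the outward normal. By stability, the derivative of $S-h$ is nonnegative under a normal variation whose speed $w>0$ is a first eigenfunction of the Jacobi operator. Use such a variation to foliate a collar $Y\times[-s_0,s_0]$, and write
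\[
g=g_s+v^2ds^2,\qquad v(\cdot,0)=w.
\]
If $s_0$ is small, the leaves satisfy
\begin{equation}\label{eq:stable}
e(S)\ge-7\delta(1+S^2).
\end{equation}

\emph{Opening the collar.} Let $X^\top$ be the component of $X$ along the leaves. We have
\begin{align*}
R_g&=R_{g_s}-2v^{-1}\Delta_{g_s}v-|A|^2-H^2-2e(H),\\
\Div X&=v^{-1}\Div_{g_s}(vX^\top)+e\langle X,e\rangle+H\langle X,e\rangle .
\end{align*}
Hence
\begin{equation}\label{eq:foliated}
\cR_\theta=\mathcal T-|A|^2-S^2-2e(S)+\theta|X^\top|^2+\theta(H-S)^2,
\end{equation}
where $\mathcal T$ depends only on the restrictions of $g_s$, $v$ and $X^\top$ to the leaf.

Let $\sigma,\rho$ be smooth functions on $[-s_0,s_0]$ with $\rho>0$ and $0\le\sigma'\le\rho$, such that $\sigma(t)=t$ and $\rho=1$ near the endpoints. Put $l=\sigma'/\rho\in[0,1]$ and define
\[
g'=g_{\sigma(t)}+v^2\rho^2dt^2,\qquad X'=X^\top+(lH-S)e',\qquad\Phi'(y,t)=\Phi(y,\sigma(t)).
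\]
Here $e'$ is the new unit normal, and the old quantities are evaluated at $s=\sigma(t)$. The gradient bounds for $\Phi$ persist. In \eqref{eq:foliated}, the terms $\mathcal T$ and $S$ are unchanged, while $A$, $H$ and $e(S)$ are multiplied by $l$. With $q=lH-S$ we obtain
\[
\cR_{30\delta}(g',X')-\cR_\delta(g,X)\ge(1-l^2)|A|^2+2(1-l)e(S)+30\delta q^2-\delta(H-S)^2 .
\]
Now $|A|^2\ge H^2/3$, $S^2\le2q^2+2H^2$ and $(H-S)^2\le2q^2+2(1-l)H^2$. By \eqref{eq:stable}, the right side is therefore at least
\[
(1-l)\big(\tfrac13-30\delta\big)H^2-14\delta\ge-14\delta .
\]
The admissible pairs $(\sigma,\rho)$ form a convex set containing $(\mathrm{id},1)$. We can thus deform to a pair with $\sigma=0$ near $t=0$. There the structure is cylindrical, after reparametrizing $t$, with metric $g_Y+w^2dt^2$ and field $X^\top-Se'$.

\emph{Removing the warping.} Put $B=\nabla\log w$ and $Z=X^\top-B$ on $Y$. For $\tau\in[0,1]$, the cylindrical data $g_Y+w^{2\tau}dt^2$ and $Z+\tau B-\tau Se$ have
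\[
\cR_\theta=R_{g_Y}+2\Div Z-|Z|^2-\tau^2|B|^2+\theta|Z+\tau B|^2-(1-\theta)\tau^2S^2 .
\]
Since $|Z+B|^2\le2|Z+\tau B|^2+2(1-\tau)^2|B|^2$, the value of $\cR_{2\theta}$ at any $\tau$ is at least the value of $\cR_\theta$ at $\tau=1$. At $\tau=0$ the structure is a product, so Lemma \ref{lemm:slow} finishes the proof.
\end{proof}

\section{From necks to surgeries}\label{sec:surgery}

We now push $\Phi$ into the $1$-skeleton of $L$, working upward from dimension two. Since $L$ is a union of faces, we have the following rule.
\begin{equation}\label{eq:rule}\tag{$*$}
\parbox{0.85\textwidth}{Suppose that $\Phi'$ maps to the cube and that $\varphi_i'=\varphi_i$ wherever $\varphi_i\in\{0,1\}$. Then the linear homotopy from $\Phi$ to $\Phi'$ stays in $L$.}
\end{equation}
Such a homotopy also preserves any gradient bound satisfied by both maps.

\begin{lemma}\label{lemm:dim2}
A closed connected oriented surface with a $\delta$-structure is a sphere, and no $\varphi_i$ takes both values $0$ and $1$ on it. If $\Phi'$ is a constant as in \eqref{eq:rule}, then the structure can be deformed to $(g',0,\Phi')$, where $g'$ is round of any sufficiently small radius.
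\end{lemma}

\begin{proof}
Taking $\psi=1$ in \eqref{eq:spectral} shows that the surface is a sphere. It also shows that a circle has no $C\delta$-structure. By Proposition \ref{prop:neck}, no $\varphi_i$ takes both values.

Move $\Phi$ linearly to $\Phi'$. Write $g=e^{2u}g_0$ with $g_0$ round. For the metrics $e^{2\tau u}g_0$, the left side of \eqref{eq:spectral} is affine in $\tau$, so it is positive definite for all $\tau\in[0,1]$. After these metrics are multiplied by a small constant, their first eigenvalues are at least $1$. So we first shrink $g$, then move $X$ linearly to the gradient field of the first eigenfunction, and finally follow the conformal path with the corresponding gradient fields.
\end{proof}

A structure is \emph{$j$-reduced} if there are finitely many disjoint necks $\Sigma\times[0,\ell]$, with $\Sigma$ a closed connected hypersurface, such that:
\begin{itemize}
\item on each neck, $\Phi$ depends only on the interval coordinate, is constant near the ends, and runs along an edge of the cube parallel to one of the first $j$ axes;
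\item outside the necks, $\varphi_1,\dots,\varphi_j$ take only the values $0$ and $1$.
\end{itemize}
In dimension three we also require each neck to be a round product cylinder with $X=0$. Its radius must be so small that a cap $D^3$ of scalar curvature at least $1$ can be attached. Every structure is $0$-reduced, and an $m$-reduced structure has image in the $1$-skeleton of $L$.

\begin{lemma}\label{lemm:dim3}
A $\delta$-structure on a closed oriented $3$-manifold can be deformed to an $m$-reduced one. Coordinates that take only the values $0$ and $1$ are not changed.
\end{lemma}

\begin{proof}
Suppose that the structure is $(j-1)$-reduced, and apply Proposition \ref{prop:neck} to $\varphi_j$. The existing necks are untouched, because $\varphi_j\in\{0,1\}$ on them.

By Lemmas \ref{lemm:slow} and \ref{lemm:dim2}, we may arrange that each component of the product collar contains a long thin round cylinder. On this cylinder $X=0$, $\varphi_j=\frac12$, and the other coordinates are constants in $\{0,1\}$. Now replace $\varphi_j$ by a function that falls slowly from $1$ to $0$ along these cylinders, equals $1$ on the rest of $\Omega$, and equals $0$ elsewhere. This is allowed by \eqref{eq:rule}, and the result is $j$-reduced.
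\end{proof}

In dimension four the same induction requires surgery. If $M$ is obtained from $M_0$ by $1$-surgeries, there is a natural surjection $\pi_1(M_0)\to\pi_1(M)$.

\begin{proposition}\label{prop:dim4}
Let $M$ be a closed connected oriented $4$-manifold with a $\delta$-structure, where $\delta\le\delta(m)$. Then $M$ is obtained by $1$-surgeries from a closed oriented PSC manifold $M_0$ such that
\[
\pi_1(M_0)\to\pi_1(M)\xrightarrow{\Phi_*}\pi_1(L)
\]
factors through a free group.
\end{proposition}

\begin{proof}
Suppose that the structure is $(j-1)$-reduced, and apply Proposition \ref{prop:neck} to $\varphi_j$. On $Y$ we have $0<\varphi_j<1$. The remaining coordinates therefore define a map $\Psi$ from $Y$ to the subcomplex
\[
L'=\{y\in[0,1]^{m-1}:[0,1]\times\{y\}\subset L\},
\]
where the $j$th coordinate is written first. On $Y$, move $\varphi_j$ to the constant $\frac12$ and apply Lemma \ref{lemm:dim3} to $\Psi$. By Lemma \ref{lemm:slow}, we may assume that $M$ contains a product $Y\times[-T,T]$ over the resulting reduced structure.

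Each neck of $Y$ gives a region $S^2\times Q$ in $M$, where $Q=[0,\ell]\times[-T,T]$ is a flat rectangle. On this region $X=0$, and $\Psi$ depends only on the first coordinate of $Q$. Choose a smooth closed disc $D\subset\operatorname{int}Q$ with
\[
D\cap\{|t|\le T/2\}=[\ell_1,\ell_2]\times[-T/2,T/2],
\]
where $\Psi$ is constant on $[0,\ell_1]$ and on $[\ell_2,\ell]$. Modify the metric on $Q\setminus\operatorname{int}D$ near the curved part of $\partial D$ so that it is a product near all of $\partial D$.

By lengthening the necks of $Y$ and the collar beforehand, we can scale this fixed picture up by any factor. So we may assume that the curvature of the modified surface and the gradient of $\Psi$ on it are less than $\delta$ in absolute value.

Replace $S^2\times D$ by $D^3\times\partial D$. Give the new piece the product of a cap metric with the metric of $\partial D$. Set $X=0$ there, and let $\Phi$ depend only on the $\partial D$ factor. After doing this for every neck of $Y$, we have a $C\delta$-structure on a closed connected oriented manifold $M^+$. The manifold $M$ is recovered from $M^+$ by $1$-surgeries. The common part of $M$ and $M^+$ carries $\pi_1(M^+)$, so the two maps to $L$ are compatible on fundamental groups.

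In $M^+$, the region $\{|t|\le T/2\}$ is a long product $Y^+\times[-T/2,T/2]$. On it $\Psi$ is locally constant, with values in the vertices of $L'$. Replace $\varphi_j$ by a function that falls slowly from $1$ to $0$ across this region, equals $1$ on the side coming from $\Omega$, and equals $0$ on the other side. This is allowed by \eqref{eq:rule}, and it gives a $j$-reduced structure on $M^+$.

After $m$ steps we reach a manifold $M_0$ with a $C\delta$-structure whose map has image in a graph. By \eqref{eq:spectral}, $M_0$ admits PSC.
\end{proof}

We use two results from the literature. The first is the stretching step in the proof of the width theorem \cite{OAwidth,OAspectral}. See \cite[\S1.2 and \S2]{OAspectral}; the separation parameters $p_i^*$ there may be taken arbitrarily small, and our $f$ is minus the sum of the logarithmic warping functions.

\begin{theorem}[OpenAI]\label{theo:stretch}
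There is $D_0>0$ with the following property. Let $(M^4,g)$ be closed and connected with $R_g\ge1$. Let $x_1,\dots,x_m$ be a maximal $D_0$-separated set, and suppose that no ball $U_i=B_g(x_i,2D_0)$ is all of $M$. Then for every $\ell$ there are a smooth metric $g'\ge g$ and a smooth function $f$ with $\cR_0(g',\nabla f)\ge\frac25$ and
\[
d_{g'}\big(\overline B_g(x_i,D_0),\,M\setminus U_i\big)>\ell\qquad\text{for all }i.
\]
\end{theorem}

\begin{theorem}[\cite{BLM}]\label{theo:BLM}
Every closed oriented PSC $4$-manifold is obtained by $0$- and $1$-surgeries from a possibly disconnected PSC orbifold with $b_1=0$.
\end{theorem}

By general position, the $0$-surgeries can be performed first and the $1$-surgeries simultaneously. We fix the following notation for such a decomposition of a connected manifold $M$. The components of the orbifold are $O_v$, their underlying spaces are $|O_v|$, and $O_v^\circ$ is what remains of $O_v$ after the cone neighborhoods are removed. The $0$-surgeries join the $O_v^\circ$ along space forms $Y_e$ to give a closed manifold $M_1$, with dual graph $G$. Finally, $M$ is obtained from $M_1$ by surgery on disjoint circles $c_j$.

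We call the decomposition \emph{null} if $b_1(O_v)=0$ and $\pi_1(O_v^\circ)\to\pi_1(M)$ is trivial for every $v$.

\begin{corollary}\label{coro:null}
A closed connected PSC $4$-manifold with residually finite fundamental group has an oriented finite cover $M$ with a null decomposition into PSC orbifolds.
\end{corollary}

\begin{proof}
Scale so that $R_g\ge1$. By residual finiteness, there is an oriented finite cover $M$ in which all loops of length at most $10D_0$ are contractible. If $M$ is simply connected, apply Theorem \ref{theo:BLM}.

Otherwise no $U_i$ is all of $M$, since $U_i$ lifts to a ball $\tilde U_i$ in the universal cover. Apply Theorem \ref{theo:stretch}. Choose smooth functions $\varphi_i:M\to[0,1]$ with $|d\varphi_i|_{g'}\le2/\ell$ that equal $1$ on $\overline B_g(x_i,D_0)$ and $0$ outside $U_i$. Let $L$ be the smallest subcomplex of the cube containing $\Phi(M)$. The number $m$ does not depend on $\ell$. So for large $\ell$ we obtain, after rescaling, a $\delta$-structure with $\delta\le\delta(m)$.

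We claim that $\Phi_*$ is injective on $\pi_1(M)$. If $U_i\cap U_j\ne\emptyset$, there is a unique deck transformation $\gamma_{ij}$ with $\tilde U_i\cap\gamma_{ij}\tilde U_j\ne\emptyset$. These form a cocycle that defines the universal cover. The sets $\{y\in L:y_i>0\}$ cover $L$, and some of them can have a common point only if the corresponding $U_i$ do. The same cocycle therefore defines a principal $\pi_1(M)$-cover of $L$, whose pullback under $\Phi$ is the universal cover. This proves the claim.

Take $M_0$ from Proposition \ref{prop:dim4} and apply Theorem \ref{theo:BLM} to it. This gives a decomposition of $M$. Each $\pi_1(O_v^\circ)$ has finite abelianization, so its image in any free group is trivial. It is therefore trivial in $\pi_1(L)$, and hence in $\pi_1(M)$.
\end{proof}

\section{Asphericity and the fundamental groups of the pieces}\label{sec:groups}

In this section and the next, $M$ is a closed connected oriented semidefinite $4$-manifold with a null decomposition. Write $\pi=\pi_1(M)$, and orient $M$ so that the form on $H_2(\tilde M)$ is positive semidefinite.

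Collapse $M_1$ onto its dual graph $G$. Let $K$ be obtained from $G$ by attaching $2$-cells along the images of the $c_j$. The kernel of $\pi_1(M_1)\to\pi_1(G)$ is normally generated by the groups $\pi_1(O_v^\circ)$, so $\pi_1(K)=\pi$.

Let $\hat M_1$ and $\hat G$ be the covers with deck group $\pi$. Then $\hat G$ is the $1$-skeleton of $\tilde K$, and $\hat M_1$ consists of copies of the $O_v^\circ$ glued according to $\hat G$. The universal cover $\tilde M$ is obtained from $\hat M_1$ by surgery on all lifts $\hat c$ of the circles. Each lift has a belt sphere $b_{\hat c}=\{0\}\times S^2\subset\tilde M$, which has self-intersection zero.

\begin{proposition}\label{prop:aspherical}
The complex $K$ is aspherical.
\end{proposition}

\begin{proof}
We must show that $H_2(\tilde K)=0$. This says that the circles $\hat c$ are linearly independent in $H_1(\hat G)$.

Suppose that $\sum n_{\hat c}[\hat c]=0$ is a nontrivial relation. Since $b_1(O_v^\circ)=0$, the map $H_1(\hat M_1;\QQ)\to H_1(\hat G;\QQ)$ is an isomorphism. After multiplying by an integer, we may thus assume that the relation holds in $H_1(\hat M_1;\ZZ)$.

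Removing circles from a $4$-manifold does not change $H_1$. So the same combination of parallel copies of the $\hat c$ bounds a $2$-chain outside the surgery regions. Cap it off with discs $D^2\times\{\mathrm{pt}\}$. This gives $x\in H_2(\tilde M)$ with $x\cdot b_{\hat c}=\pm n_{\hat c}$ for every $\hat c$. If $n_{\hat c}\ne0$, then
\[
(x+tb_{\hat c})^2=x^2\pm2tn_{\hat c}
\]
takes both signs as $t$ ranges over $\ZZ$. This is a contradiction.
\end{proof}

Let $A$ be a group and $F$ a free group. Elements of $A*F$ form a \emph{nonsingular system} if their images in $H_1(F;\QQ)$ are linearly independent. The following result is due to Gerstenhaber and Rothaus \cite{GR} for finite $A$, and to Howie \cite{Howie} for locally indicable $A$.

\begin{theorem}[\cite{OAhowie}]\label{theo:howie}
If $r_1,\dots,r_n\in A*F$ is a nonsingular system, then $A$ injects into $(A*F)/\langle\!\langle r_1,\dots,r_n\rangle\!\rangle$.
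\end{theorem}

\begin{proposition}\label{prop:simply}
Each $|O_v|$ is simply connected.
\end{proposition}

\begin{proof}
In $\hat M_1$, collapse each cylinder $Y_e\times[0,1]$ to an interval. This gives a surjection
\[
\pi_1(\hat M_1)\to A*F,
\]
where $F=\pi_1(\hat G)$ and $A$ is the free product of the groups $\pi_1(|O_v|)$ over the vertices of $\hat G$. Since $\tilde M$ is simply connected, the images of the $\hat c$ normally generate $A*F$.

Any $a\in A$ thus lies in the normal closure of finitely many of them. By Proposition \ref{prop:aspherical} these form a nonsingular system. Theorem \ref{theo:howie} gives $a=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:smooth}]
Combine Corollary \ref{coro:null} and Proposition \ref{prop:simply}.
\end{proof}

\section{The intersection form and the homotopy type}\label{sec:homotopy}

Write $\Lambda=\ZZ\pi$. By Proposition \ref{prop:aspherical}, $\pi$ is torsion-free.

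If $W$ is a thickening of an aspherical $2$-complex, then $\pi_2(\partial W)\cong H_3(\tilde W,\partial\tilde W)$. This module is generated by the belt spheres of the $2$-handles. They are disjoint and framed, so the intersection form on $\pi_2(\partial W)$ vanishes. Together with the surgery theorem \cite{GL,SY}, this proves the converse assertion of Theorem \ref{theo:main}.

\begin{lemma}\label{lemm:stable}
There are closed simply connected $4$-manifolds $Z_0,Z$, a thickening $W$ of $K$, and a diffeomorphism
\[
M\#Z_0\cong\partial W\#Z
\]
under which
\begin{equation}\label{eq:split}
\pi_2(M)=\pi_2(\partial W)\oplus P,\qquad P\oplus\big(\Lambda\otimes H_2(Z_0)\big)=\Lambda\otimes H_2(Z).
\end{equation}
Here $P$ is a finitely generated projective $\Lambda$-module on which the equivariant intersection form is nonsingular.
\end{lemma}

\begin{proof}
In each $Y_e$ choose a framed link on which surgery gives $S^3$. Surgery on this link in the middle of $Y_e\times[0,1]$ produces two copies of the trace of that surgery, glued along $S^3$. Perform these surgeries on $M_1$, together with surgeries on circles that generate each $\pi_1(O_v^\circ)$. The result consists of simply connected pieces glued along $3$-spheres according to $G$. So it is the connected sum of a simply connected manifold $Z$ with copies of $S^1\times S^3$.

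We may choose the new circles disjoint from the $c_j$. They are null-homotopic in $M$, so surgery on them changes $M$ to $M\#Z_0$, where $Z_0$ is a connected sum of $S^2$-bundles over $S^2$. On the other hand, the $c_j$ can be isotoped off the summand $Z$, and surgery on them gives $\partial W\#Z$. This is the required diffeomorphism.

The submodule $E=\pi_2(\partial W)$ is the radical of the form on $\pi_2(M\#Z_0)$. It is orthogonal to $\Lambda\otimes H_2(Z_0)$, so it lies in $\pi_2(M)$. Modulo $E$ we have an isometry
\[
\big(\pi_2(M)/E\big)\oplus\big(\Lambda\otimes H_2(Z_0)\big)\cong\Lambda\otimes H_2(Z).
\]
Thus $\pi_2(M)=E\oplus P$, with $P$ projective and nonsingular. The submodule $P\oplus(\Lambda\otimes H_2(Z_0))$ is the graph of a homomorphism $\eta:\Lambda\otimes H_2(Z)\to E$. It remains to make $\eta=0$.

Before doing surgery on $c_j$, push a small arc of it along a path to $Z$, sweep the arc over a sphere representing $a\in H_2(Z)$, and bring it back. In dimension four this homotopy is generically an isotopy that avoids the other circles. It returns $c_j$ to itself, possibly with a different framing. Extending it to an ambient isotopy gives a diffeomorphism $\partial W\#Z\to\partial W'\#Z$, where $W'$ is again a thickening of $K$.

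This diffeomorphism preserves the classes of the belt spheres $b_i$. A cycle in $Z$ acquires a copy of the belt sphere each time the moving circle crosses it. So the diffeomorphism acts on $y\in H_2(Z)$ by
\[
y\mapsto y\pm(y\cdot a)\,gb_j,
\]
where $g\in\pi$ is determined by the path and is arbitrary. The $b_j$ generate $E$, and the form on $H_2(Z)$ is unimodular. Hence a finite sequence of these moves cancels $\eta$.
\end{proof}

Next we apply Donaldson's theorem to finite covers, an idea used for $\pi=\ZZ$ in \cite{FHMT}.

\begin{lemma}\label{lemm:standard}
If $\pi$ is residually finite, then $P$ has an orthonormal $\Lambda$-basis.
\end{lemma}

\begin{proof}
Let $\pi'\subset\pi$ be a normal subgroup of finite index, and let $M'$ and $M_1'$ be the corresponding covers. The coinvariants $P'=\ZZ\otimes_{\ZZ\pi'}P$ form a unimodular lattice that maps isometrically to $H_2(M')$.

The belt spheres of the $c_j$ have square zero in $\tilde M$, so they lie in the radical of its semidefinite form. Classes from $P'$ are therefore orthogonal to all belt spheres in $M'$, and they can be represented outside the surgery regions. This gives an isometric map from $P'$ to $H_2(M_1')/\text{torsion}$.

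The $Y_e$ are rational homology spheres, so $H_2(M_1';\QQ)$ is an orthogonal sum of copies of the $H_2(O_v^\circ;\QQ)$. Cycles in $O_v^\circ$ can be moved off the circles and lifted to $\tilde M$. It follows that $M_1'$ is positive definite. Donaldson's theorem \cite{Donaldson}, which holds for any fundamental group, says that its form is the standard one on $\ZZ^s$. A unimodular sublattice of $\ZZ^s$ is an orthogonal summand, and so it is spanned by vectors of square $1$. This applies to $P'$.

Suppose that $P\ne0$. We claim that $P$ contains a vector of square $1$. Write $P$ as the image of an idempotent matrix $e$ acting on $\Lambda^n$. Let $U$ be the hermitian matrix of the form, extended by zero on $\ker e$. By nonsingularity, $VU=e$ for some matrix $V$.

The images of $U$ and $V$ over $\ZZ[\pi/\pi']$ have operator norms bounded independently of $\pi'$, and the image of $U$ is nonnegative. For $x\in P'$, the Euclidean norm of the coefficient vector therefore satisfies
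\[
|x|^2=|VUx|^2\le\|V\|^2\|U\|\,(x\cdot x)\le C_1\,(x\cdot x),
\]
with $C_1$ independent of $\pi'$.

Fix a word metric on $\pi$. Let $r\ge1$ bound the lengths of the group elements that occur in $e$ and $U$. By residual finiteness, we can choose $\pi'$ so that $P'\ne0$ and $\pi'$ contains no nontrivial element of length at most $10r(C_1+1)$. Take $x\in P'$ with $x\cdot x=1$. Its support in $\pi/\pi'$ has at most $C_1$ points.

If the support split into two nonempty sets at distance greater than $2r$, then the two parts of $x$ would be orthogonal nonzero elements of $P'$. This is impossible, so the support has diameter at most $2rC_1$. By the choice of $\pi'$, we can lift $x$ to $\tilde x\in\Lambda^n$ with $e\tilde x=\tilde x$ and $\tilde x\cdot\tilde x=1$. This proves the claim.

The form on $P$ is positive definite. For $g\ne1$ we have $g\tilde x\ne\pm\tilde x$, because $\tilde x$ has finite support and $\pi$ is torsion-free. The Cauchy--Schwarz inequality then gives $\tilde x\cdot g\tilde x=0$. Thus $\Lambda\tilde x$ is an orthogonal summand with form $\langle1\rangle$, and the argument applies again to its complement. The rank of $\ZZ\otimes_\Lambda P$ drops each time, so the process ends.
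\end{proof}

\begin{proposition}\label{prop:homotopy}
If $P$ has an orthonormal $\Lambda$-basis with $k$ elements, then $M$ is homotopy equivalent to $\partial W\#k\CP$.
\end{proposition}

\begin{proof}
Write $\partial W\simeq J\cup_\alpha e^4$ with $J$ a $3$-complex. Then $\partial W\#Z$ is obtained from the wedge of $J$ with $b_2(Z)$ two-spheres by attaching a $4$-cell. The attaching map is the sum of $\alpha$ and an element of Whitehead's group $\Gamma(\Lambda\otimes H_2(Z))\subset\pi_3$.

By \eqref{eq:split}, we may change the basis of spheres to one consisting of the given basis of $P$ and a basis of $H_2(Z_0)$. Attaching $3$-cells along the latter spheres recovers the homotopy type of $M$. Hence
\[
M\simeq J'\cup_{\alpha+\xi}e^4,\qquad J'=J\vee\bigvee_kS^2,\qquad\xi\in\Gamma(\Lambda^k).
\]
Likewise $\partial W\#k\CP\simeq J'\cup_{\alpha+\xi_0}e^4$, where $\xi_0$ is the sum of the Hopf maps.

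The group $\Gamma(\Lambda^k)$ is free abelian on the Hopf maps and the Whitehead products of the lifted spheres. Since $\pi$ is torsion-free, it permutes these generators freely. The image of $\xi$ in the coinvariants is thus given by the sums of its coefficients over the orbits.

These sums are the cup products, on $\tilde M$, of the compactly supported cocycles dual to the lifted spheres. By Poincar\'e duality they form the inverse of the intersection matrix of those spheres, which is the identity. The same holds for $\xi_0$. So $\alpha+\xi$ and $\alpha+\xi_0$ agree in $\ZZ\otimes_\Lambda\pi_3(J')$.

Let $B\supset J'$ be the second Postnikov stage of $J'$. It is also the second Postnikov stage of both $4$-complexes. Since $J'$ is three-dimensional, the map
\[
H_4(B)\to H_4(B,J')\cong\ZZ\otimes_\Lambda\pi_3(J')
\]
is injective. It sends the two fundamental classes to the two attaching maps, so these classes agree in $H_4(B)$. By Baues--Bleile \cite[\S3]{BB}, an oriented $4$-dimensional Poincar\'e complex is determined up to homotopy equivalence by its second Postnikov stage and the image of its fundamental class.
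\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Take the finite cover $M$ given by Corollary \ref{coro:null}. It has the same universal cover as $N$, so it is semidefinite. Now apply Proposition \ref{prop:aspherical}, Lemmas \ref{lemm:stable} and \ref{lemm:standard}, and Proposition \ref{prop:homotopy}. The converse was proved at the start of this section.
\end{proof}

\section{Groups that need not be residually finite}\label{sec:L2}

Residual finiteness was used only in Corollary \ref{coro:null} and Lemma \ref{lemm:standard}. When $b_2^{(2)}=0$, an Euler characteristic count replaces the first, and the second is not needed. We refer to \cite{Lueck} for $L^2$-Betti numbers.

\begin{proof}[Proof of Theorem \ref{theo:L2}]
Put $M=N$ and take any decomposition given by Theorem \ref{theo:BLM}. We show that it is null. Since $\pi$ is torsion-free, each $\pi_1(Y_e)$ maps trivially to $\pi$. Hence $\pi_1(O_v^\circ)\to\pi$ factors through $\pi_1(|O_v|)$. In the next paragraph, homology has coefficients in the von Neumann algebra of $\pi$. All $L^2$-Betti numbers refer to the induced $\pi$-covers.

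Let $M_2$ be the complement of the open surgery neighborhoods in $M_1$. Up to homotopy, $M$ is obtained from $M_2$ by adding $2$- and $4$-cells, and $M_1$ by adding $3$- and $4$-cells. So $H_2(M_2)$ injects into $H_2(M)$ and surjects onto $H_2(M_1)$. This gives $b_2^{(2)}(M_1)=0$. Since $H_1(Y_e)=H_2(Y_e)=0$, the Mayer--Vietoris sequence gives $b_2^{(2)}(|O_v|)=0$ for every $v$.

Suppose that $\pi_1(|O_v|)$ has nontrivial, and hence infinite, image in $\pi$. Then $b_0^{(2)}$ and $b_4^{(2)}$ of $|O_v|$ also vanish, so $\chi(|O_v|)\le0$. But $|O_v|$ is a closed oriented rational homology manifold with $b_1=0$, so $\chi(|O_v|)\ge2$. This contradiction shows that the decomposition is null.

The intersection form on $H_2(\tilde M)$ factors through reduced $L^2$-cohomology, so it vanishes. Thus $M$ is semidefinite, and $P=0$ in Lemma \ref{lemm:stable}. Propositions \ref{prop:aspherical}, \ref{prop:simply} and \ref{prop:homotopy} give the result.
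\end{proof}

\begin{thebibliography}{99}

\bibitem{BLM} R.~H. Bamler, C.~Li and C.~Mantoulidis, \emph{Decomposing $4$-manifolds with positive scalar curvature}, Adv. Math. \textbf{430} (2023); arXiv:2206.09335.

\bibitem{BB} H.-J. Baues and B.~Bleile, \emph{Poincar\'e duality complexes in dimension four}, Algebr. Geom. Topol. \textbf{8} (2008), 2355--2389.

\bibitem{Carr} R.~Carr, \emph{Construction of manifolds of positive scalar curvature}, Trans. Amer. Math. Soc. \textbf{307} (1988), 63--74.

\bibitem{CL} O.~Chodosh and C.~Li, \emph{Generalized soap bubbles and the topology of manifolds with positive scalar curvature}, Ann. of Math. \textbf{199} (2024), 707--740.

\bibitem{CLL} O.~Chodosh, C.~Li and Y.~Liokumovich, \emph{Classifying sufficiently connected PSC manifolds in $4$ and $5$ dimensions}, Geom. Topol. \textbf{27} (2023), 1635--1655.

\bibitem{Donaldson} S.~K. Donaldson, \emph{The orientation of Yang--Mills moduli spaces and $4$-manifold topology}, J. Differential Geom. \textbf{26} (1987), 397--428.

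\bibitem{FHMT} S.~Friedl, I.~Hambleton, P.~Melvin and P.~Teichner, \emph{Non-smoothable four-manifolds with infinite cyclic fundamental group}, Int. Math. Res. Not. (2007).

\bibitem{GR} M.~Gerstenhaber and O.~S. Rothaus, \emph{The solution of sets of equations in groups}, Proc. Nat. Acad. Sci. U.S.A. \textbf{48} (1962), 1531--1533.

\bibitem{Gromov} M.~Gromov, \emph{Four lectures on scalar curvature}, arXiv:1908.10612.

\bibitem{GL} M.~Gromov and H.~B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. \textbf{111} (1980), 423--434.

\bibitem{HKT} I.~Hambleton, M.~Kreck and P.~Teichner, \emph{Topological $4$-manifolds with geometrically two-dimensional fundamental groups}, J. Topol. Anal. \textbf{1} (2009), 123--151.

\bibitem{Hillman} J.~A. Hillman, \emph{$PD_4$-complexes and $2$-dimensional duality groups}, arXiv:1303.5486.

\bibitem{Howie} J.~Howie, \emph{On pairs of $2$-complexes and systems of equations over groups}, J. Reine Angew. Math. \textbf{324} (1981), 165--174.

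\bibitem{Lueck} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{OAwidth} OpenAI, \emph{Positive scalar curvature and uniform codimension-two width}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{OAspectral} OpenAI, \emph{Spectral scalar curvature and uniform Urysohn width}, preprint, October 2026, \url{https://github.com/openai/math}.

\bibitem{OAhowie} OpenAI, \emph{Nonsingular systems of equations over arbitrary groups}, preprint, October 2026, \url{https://github.com/openai/math}.

\bibitem{SY} R.~Schoen and S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. \textbf{28} (1979), 159--183.

\bibitem{Zhu} J.~Zhu, \emph{Width estimate and doubly warped product}, Trans. Amer. Math. Soc. \textbf{374} (2021), 1497--1511.

\end{thebibliography}

\end{document}
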